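\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\polylog}{\mathrm{polylog}}

\begin{document}
\title{Approximate graph coloring in insertion-only streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How much memory does it take to color an $n$-vertex graph approximately in one pass over its edges? Splitting the vertices into $\alpha$ groups and storing the edges inside the groups gives an $\alpha$-approximate coloring with $O(n^2/\alpha)$ bits. Storing a random induced subgraph gives an $\alpha$-approximate estimate of the chromatic number with $\widetilde O(n^2/\alpha^2)$ bits. For insertion-only streams and polynomially large $\alpha$, the best lower bound for either task has been $\Omega(n^2/\alpha^5)$. We show that both algorithms are essentially optimal. Finding an $\alpha$-approximate coloring requires $\Omega(n^2/(\alpha\log^6\alpha))$ bits, and estimating the chromatic number requires $n^{2-\varepsilon}/\alpha^2$ bits for every fixed $\varepsilon>0$. Thus the best approximation ratio of a one-pass semi-streaming algorithm is $n/\polylog\, n$ for finding a coloring and $n^{1/2\pm o(1)}$ for estimating the chromatic number. Both proofs merge color classes along a tree, revealing each merge only after the edges that constrain it have passed.
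\end{abstract}

\section{Introduction}

A proper coloring divides the vertices of a graph into classes that contain no edge, and the chromatic number $\chi(G)$ is the least number of classes needed. The polynomial-time approximability of the problem is well understood: for every $\varepsilon>0$ it is NP-hard to approximate $\chi(G)$ within a factor $n^{1-\varepsilon}$~\cite{FK,Zuc}.

In the streaming model the scarce resource is memory. The edges arrive one by one, and the algorithm may compute for as long as it likes but cannot store the graph. Of particular interest are \emph{semi-streaming} algorithms, which use $n\cdot\polylog\, n$ bits~\cite{FKMSZ}. Hardness in this model is unconditional, and it does not follow from NP-hardness.

\medskip\noindent
{\bf Approximate coloring of streamed graphs.}
Most work on streaming coloring aims at a combinatorial bound on the number of colors. One semi-streaming pass suffices for $\Delta+1$ colors, where $\Delta$ is the maximum degree~\cite{ACK}, for the bound of Brooks' theorem~\cite{AKM}, and for a number of colors close to the degeneracy~\cite{BCG}. These bounds can be very far from $\chi(G)$.

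Less is known when the benchmark is $\chi(G)$ itself. Deciding $3$-colorability takes nearly quadratic space~\cite{ACKP}. Cormode, Dark and Konrad~\cite{CDK} showed that an $\alpha$-approximation needs $\Omega(n^2/\alpha^7)$ bits. Assadi, Sundaresan and Yazdanyar~\cite{ASY} began a systematic study of the question of how well the chromatic number of a streamed graph can be estimated. They gave a vertex sampling algorithm with space $\widetilde O(n^2/\alpha^2)$ and proved it optimal for \emph{dynamic} streams, where edges may also be deleted. For insertion-only streams they proved that separating $\chi\le q$ from $\chi\ge q^2/4$ takes $\Omega(n^2/q^5)$ bits. They also proved lower bounds for $q$ versus $2^{\Omega(q)}$ when $q=o(\log n/\log\log n)$, which concern ratios $n^{o(1)}$. Thoumi~\cite{Tho} raised $q^2/4$ to $(q-1)^2$. He also showed that the absence of deletions can help: one semi-streaming pass separates $\chi\le3$ from $\chi>\lceil n^{1/3}\rceil$, which is impossible in dynamic streams.

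These results leave the best semi-streaming ratio between $n^{1/5}$ and about $n^{1/2}$ for estimating $\chi(G)$, and between $n^{1/5}$ and about $n$ for finding a coloring. In contrast, the space needed to approximate the maximum clique and the maximum independent set has long been known to be $\widetilde\Theta(n^2/\alpha^2)$~\cite{HSSW}.

\paragraph{Our contribution.}
We close both gaps, for all polynomial approximation ratios. Finding a coloring takes space $n^2/\alpha$, up to a factor polylogarithmic in $\alpha$. Estimating the chromatic number takes space $n^2/\alpha^2$, up to a factor $n^{o(1)}$.

The union of two $q$-colorable graphs is $q^2$-colorable, so a reduction with few players can only create a limited gap. Assadi et al.~\cite{ASY} overcome this with many players, each of whom multiplies the gap. We also use many stages. Their stages rely on generalized Ruzsa--Szemer\'edi graphs, and the known constructions of such graphs limit the result. Our stages need no extremal graphs. We start from many small pieces, each with $r$ color classes, and merge the pieces along a tree. Before each merge the stream presents random edges between the pieces. Only later does it reveal which classes were merged. The classes grow at every level, while the number of possible partners of a class stays large. It is this number that determines the memory needed.

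\medskip\noindent
{\bf Organization of the paper.}
Section~\ref{sec:prel} fixes the model and the tools, and Section~\ref{sec:results} states the results. The lower bound for finding a coloring is proved in Section~\ref{sec:find}, and the one for estimation in Section~\ref{sec:est}. Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prel}

{\bf Notation.}
Graphs are simple and undirected. We write $\ind(G)$ for the size of a largest independent set, $[n]$ for $\{1,\dots,n\}$, and $\log$ for the binary logarithm. A graph is \emph{complete multipartite} if its vertices can be partitioned so that two vertices are adjacent exactly when they lie in different parts. Cliques and edgeless graphs are special cases. An \emph{$\alpha$-approximate coloring} is a proper coloring with at most $\alpha\chi(G)$ colors. An \emph{$\alpha$-estimate} is a number between $\chi(G)$ and $\alpha\chi(G)$.

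\medskip\noindent
{\bf Streaming algorithms.}
The vertex set is known in advance. Each edge appears exactly once, in an order chosen by an adversary. An algorithm with \emph{space $S$} has at most $2^S$ states and free access to a random string. Its next state is an arbitrary function of the current state, the current edge and the random string. Its output is a function of the final state and the random string. On every input the output must be correct with probability at least $2/3$.

Our hard streams consist of phases, and within a phase the edges arrive in a fixed order, say lexicographically. An instance with fewer than $n$ vertices is padded with isolated vertices.

\medskip\noindent
{\bf Probability inequalities.}
We denote total variation distance by $\tv$, and mutual information in bits by $I$. Besides the chain rule for mutual information we use the following facts.
\begin{itemize}
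\item \emph{Data processing.} Applying the same randomized function to two random variables does not increase their distance.
\item \emph{Pinsker's inequality.} The Kullback--Leibler divergence satisfies $D(P\|Q)\ge 2\,\tv(P,Q)^2$.
\item \emph{Hoeffding's inequality.} The average of $L$ independent uniform signs exceeds $\lambda$ in absolute value with probability at most $2e^{-\lambda^2L/2}$.
\end{itemize}

\section{Results}\label{sec:results}

The two main theorems are as follows.

\begin{theorem}\label{thm:find}
There is a constant $c_0>0$ such that for $2\le\alpha\le c_0n/\log^2n$, every one-pass algorithm that finds an $\alpha$-approximate coloring of $n$-vertex graphs uses space
\[
\Omega\!\left(\frac{n^2}{\alpha\log^6\alpha}\right).
\]
\end{theorem}

\begin{theorem}\label{thm:est}
For every $\varepsilon\in(0,1)$ there is an $n_0$ such that for $n\ge n_0$ and $1\le\alpha\le n^{1-\varepsilon}$, every one-pass algorithm that computes an $\alpha$-estimate of the chromatic number of $n$-vertex graphs uses space at least $n^{2-\varepsilon}/\alpha^2$.
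\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|c|c}
\hline
 & Finding a coloring & Estimating $\chi(G)$\\
\hline
Lower bound of \cite{CDK} & $\Omega(n^2/\alpha^7)$ & $\Omega(n^2/\alpha^7)$\\
Lower bound of \cite{ASY,Tho} & $\Omega(n^2/\alpha^5)$ & $\Omega(n^2/\alpha^5)$\\
Theorems~\ref{thm:find} and~\ref{thm:est} & $\Omega(n^2/(\alpha\log^6\alpha))$ & $n^{2-\varepsilon}/\alpha^2$\\
\hline
Upper bound (folklore; \cite{ASY}) & $O(n^2/\alpha)$ & $\widetilde O(n^2/\alpha^2)$\\
\hline
\end{tabular}
\caption{Space for approximation ratio $\alpha$ in one pass over an insertion-only stream.}
\label{tab}
\end{table}

Table~\ref{tab} compares the theorems with earlier bounds. Together they show that finding a coloring is harder than estimating its size by a factor of about $\alpha$. Theorem~\ref{thm:est} with $\alpha=n^{1/2-\varepsilon}$ gives space $n^{1+\varepsilon}$, so the best semi-streaming ratio for estimation is $n^{1/2\pm o(1)}$. The proof of Theorem~\ref{thm:find} also gives the following promise version.

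\begin{corollary}\label{cor}
For $3\log n\le q\le n$, every one-pass algorithm that properly colors $q$-colorable graphs with at most $n/(60\log n)$ colors uses space $\Omega(nq/\log^5n)$.
\end{corollary}

In particular, for fixed $a\ge0$ and large $n$, space $n\log^an$ does not suffice to color $\log^{a+6}n$-colorable graphs with $n/(60\log n)$ colors. A semi-streaming algorithm thus gains at most a polylogarithmic factor over giving every vertex its own color.

The matching algorithms are not new. The first is folklore and the second is due to~\cite{ASY}. Both also work with deletions. We include the short analysis for completeness.

\begin{proposition}
For $1\le\alpha\le n$, one pass suffices to find an $\alpha$-approximate coloring in space $O(n^2/\alpha)$, and to compute an $\alpha$-estimate in space $O(n^2\log^2n/\alpha^2)$.
\end{proposition}
\begin{proof}
For the first claim, split the vertices into $\lfloor\alpha\rfloor$ groups of almost equal size. Store the adjacency matrix of each group, and color each group optimally with its own palette.

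For the second claim let $p=20(1+\ln n)/\alpha$. If $p\ge1$, store the graph. Otherwise put each vertex into a set $U$ independently with probability $p$. Give up if $|U|>10pn$, which has probability at most $1/10$. Store $G[U]$ and output $\alpha\max\{1,\chi(G[U])\}$. This is at most $\alpha\chi(G)$, and it is at least $\chi(G)$ if $\chi(G)\le\alpha$.

Suppose $\chi(G)>\alpha$, and let $W$ maximize $\rho=|W|/\ind(G[W])$. Repeatedly removing a largest independent set shows that $\chi(G)\le\rho(1+\ln n)$. So $p|W|\ge20$, and by Chebyshev's inequality $|U\cap W|\ge p|W|/2$ with probability at least $4/5$. In that case $\chi(G[U])\ge p\rho/2\ge\chi(G)/\alpha$.
\end{proof}

\section{Finding a coloring}\label{sec:find}

We first describe the idea informally.

\medskip\noindent
{\bf Merging labels.}
Take two sets of vertices, each divided into $r$ classes by a label in $\Z_r$. Every vertex of the first set gets $r$ random bits. Each bit says whether the vertex is joined to one class of the second set. After these edges have passed, a random cyclic shift matches the classes of the two sets, and matched classes are merged. One bit of each vertex now decides whether it has neighbors in its own class. An algorithm with far fewer than $r$ bits per vertex knows almost nothing about this bit.

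If the bits are rarely equal to $1$, few vertices are in conflict, and we set them aside. After $k$ rounds the classes have size about $2^k$ and the graph is $O(kr)$-colorable. The algorithm may learn the classes, but it cannot be sure of the absence of edges inside them.

\medskip\noindent
{\bf Two precautions.}
Setting aside exactly the vertices in conflict would disclose all the relevant bits, and a parity check would then detect a single wrong one. We therefore also set aside some vertices at random. Further, we want to join different classes at the end, so that the algorithm cannot mix them. No edge may be repeated, so we reserve about half of all vertex pairs for this purpose in advance.

\subsection{Construction details}

Let $k,r\ge1$ be integers, $N=2^kr$ and $\theta=1/(20k)$. The vertex set is $V=\Z_r\times\{0,1\}^k$. We write $v=(v_0,v_1,\dots,v_k)$ and call $(v_1,\dots,v_k)$ the \emph{row} of $v$. For $u,v$ in different rows, the \emph{level} of the pair is the largest $j\ge1$ with $u_j\ne v_j$. Its \emph{owner} is the vertex whose $j$th coordinate is $1$.

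Fix a graph $R$ on the $2^k$ rows in which every induced complete multipartite subgraph has at most $2k+1$ vertices. Lemma~\ref{lem:R} shows that $R$ exists. A pair of vertices is \emph{open} if their rows are adjacent in $R$. All other pairs, including those within a row, are \emph{reserved}.

We make the following independent random choices. For each $j\in[k]$ we pick a uniform shift $s_j\in\Z_r$ and two matrices $X_j,E_j\in\{0,1\}^{V\times\Z_r}$, whose entries are independent and equal to $1$ with probability $\theta$. We also pick a uniform vertex $w\in V$. The \emph{label} of $v$ after round $j$ is
\[
y_j(v)=v_0+\sum_{i=1}^jv_is_i\in\Z_r\qquad(0\le j\le k).
\]
The sets of \emph{live} vertices are $L_0=V$ and
\[
L_j=\{u\in L_{j-1}:\ u_j=0\ \text{ or }\ X_j(u,s_j)=E_j(u,s_j)=0\}.
\]
The stream has $k+1$ phases.
\begin{itemize}
\item \emph{Phase $j\in[k]$, run with a matrix $Z\in\{0,1\}^{V\times\Z_r}$.} For every open pair $u,v\in L_{j-1}$ of level $j$ with owner $u$, insert the edge $uv$ if $Z\bigl(u,\,y_{j-1}(v)-y_{j-1}(u)\bigr)=1$.
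\item \emph{Phase $k+1$.} Insert every reserved pair $u,v\in L_k$ with $y_k(u)\ne y_k(v)$.
\end{itemize}
No pair is considered twice. The \emph{plain} stream runs phase $j$ with $X_j$. The \emph{planted} stream runs it with $X_j^w$, which is $X_j$ with the entry $(w,s_j)$ set to $1$. Both streams use the same sets $L_j$, defined from the unmodified matrices.

The two vertices of a pair of level $j$ agree in all coordinates after the $j$th. So if $u$ is the owner and $i\ge j$, then
\begin{equation}\label{eq:label}
y_i(u)=y_i(v)\quad\Longleftrightarrow\quad y_{j-1}(v)-y_{j-1}(u)=s_j.
\end{equation}
Thus the open pairs of level $j$ that end up with equal labels are governed by column $s_j$.

\subsection{Theoretical analysis}

The first three lemmas are combinatorial.

\begin{lemma}\label{lem:R}
There is a graph $R$ on $2^k$ vertices with no induced complete multipartite subgraph on more than $2k+1$ vertices.
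\end{lemma}
\begin{proof}
Take a uniformly random graph and let $t=2k+2$. A set of size $t$ has at most $t!$ partitions. So the expected number of $t$-sets that induce a complete multipartite graph is at most
\[
\binom{2^k}{t}\,t!\;2^{-t(t-1)/2}\le2^{t(k-(t-1)/2)}<1 .
\]
Any larger such set would contain one of size $t$.
\end{proof}

\begin{lemma}\label{lem:chi}
The planted graph is always $3kr$-colorable.
\end{lemma}
\begin{proof}
The planted and plain graphs differ only in edges at $w$. Since $(k+1)r+1\le3kr$, it suffices to color the plain graph with $(k+1)r$ colors. Let $D_j=L_{j-1}\setminus L_j$ for $j\in[k]$, and $D_{k+1}=L_k$. Give $v\in D_j$ the color $(j,y_{j-1}(v))$.

Consider an edge inside $D_j$ that was inserted in phase $i$. Its endpoints lie in $L_{i-1}$, so $i\le j$. If $i=j=k+1$, their labels differ by construction. The case $i=j\le k$ cannot occur, since all vertices of $D_j$ have $j$th coordinate $1$. If $i<j$, the owner $u$ lies in $L_i$ and has $u_i=1$, so $X_i(u,s_i)=0$. The edge therefore comes from a column other than $s_i$. By~\eqref{eq:label} its endpoints have different labels $y_{j-1}$.
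\end{proof}

Let $\varphi$ be any assignment of colors to $V$. A vertex $u\in L_k$ is \emph{exposed} if it owns an open pair $u,v$ with $v\in L_k$, $y_k(v)=y_k(u)$ and $\varphi(v)=\varphi(u)$.

\begin{lemma}\label{lem:exposed}
If no edge of phase $k+1$ is monochromatic under $\varphi$, then each color class contains at most $2k+1$ unexposed vertices of $L_k$.
\end{lemma}
\begin{proof}
Let $u\ne v$ be unexposed vertices of $L_k$ with the same color. If their labels $y_k$ differ, the pair is open, since otherwise it would be an edge of phase $k+1$. If their labels agree, then they lie in different rows, because the labels within a row are distinct. The pair is then reserved, since otherwise its owner would be exposed.

So the unexposed vertices of one color lie in distinct rows, and two of these rows are adjacent in $R$ exactly when the labels differ. The rows induce a complete multipartite subgraph of $R$.
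\end{proof}

Next we show that a short message hides a random bit, even from someone who sees most of the other bits. This is a variant of the chain rule argument for the Index problem and its augmented version~\cite{KNR,MNSW}.

\begin{lemma}\label{lem:index}
Let $X_1,\dots,X_m$ be independent bits, each equal to $1$ with probability $\theta\le1/4$. Let $M$ be a function on $\{0,1\}^m$ with at most $2^S$ values. Independently of $X$, choose $i\in[m]$ uniformly, and let $B$ contain each index other than $i$ independently with probability $1-\theta$. Write $X^{i\to b}$ for $X$ with the $i$th bit set to $b$. Then
\[
\tv\Bigl(\bigl(M(X^{i\to0}),i,B,X_B\bigr),\ \bigl(M(X^{i\to1}),i,B,X_B\bigr)\Bigr)\le\frac1\theta\sqrt{\frac Sm}.
\]
\end{lemma}
\begin{proof}
Write $M$ for $M(X)$. For $t\in[0,1]$ let $\phi_i(t)$ be the average of $I(X_i;M\mid X_C)$ over a set $C$ that contains each index other than $i$ independently with probability $t$. The bits are independent, so $I(X_i;M\mid X_C)=I(X_i;M,X_C)$. Hence $\phi_i$ is nondecreasing.

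Give the indices independent uniform times in $[0,1]$, and apply the chain rule in the order of these times. Averaging over the times gives
\[
\sum_{i=1}^m\int_0^1\phi_i(t)\,dt=I(X;M)\le S .
\]
By monotonicity, $\E_i\,\phi_i(1-\theta)\le S/(\theta m)$.

Now fix $i$, $B$ and the value of $X_B$. Let $P_b$ be the law of $M$ when in addition $X_i=b$. By Pinsker's inequality, the conditional mutual information between $X_i$ and $M$ is at least
\[
\theta\,D\bigl(P_1\,\|\,(1-\theta)P_0+\theta P_1\bigr)\ge2\theta(1-\theta)^2\,\tv(P_0,P_1)^2\ge\theta\,\tv(P_0,P_1)^2 .
\]
So $\E\,\tv(P_0,P_1)^2\le S/(\theta^2m)$. The distance in the statement equals $\E\,\tv(P_0,P_1)$, and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

For a deterministic algorithm, define the \emph{view} to consist of its final state, the vertex $w$, the shifts $s_1,\dots,s_k$ and the sets $L_1,\dots,L_k$.

\begin{lemma}\label{lem:views}
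For a deterministic algorithm with space $S$, the views on the plain and the planted stream have distance at most $20k^2\sqrt{S/(Nr)}$.
\end{lemma}
\begin{proof}
Let $\mathcal H_j$ be the view when phases $i\le j$ are run with $X_i$ and phases $j<i\le k$ with $X_i^w$. Then $\mathcal H_0$ is the planted view and $\mathcal H_k$ is the plain view. It suffices to show that $\tv(\mathcal H_{j-1},\mathcal H_j)\le\theta^{-1}\sqrt{S/(Nr)}$ for each $j\in[k]$.

Fix $s_i,X_i,E_i$ for all $i<j$. This fixes the first $j-1$ phases of both streams, as well as $L_{j-1}$ and $y_{j-1}$. The state after phase $j$ is now a function $M(Z)$ of the matrix $Z$ used in that phase. It is $M(X_j)$ in $\mathcal H_j$ and $M(X_j^w)$ in $\mathcal H_{j-1}$. In both cases the view is obtained by the same rule from this state, from $(w,s_j,L_j)$, and from the independent choices of the later rounds.

The position $e=(w,s_j)$ is uniform among the $Nr$ entries. Let $B$ be the set of positions other than $e$ at which $E_j$ is $0$. Condition on the values of $X_j(e)$ and $E_j(e)$. They are independent of $e$, of $B$ and of the other entries of $X_j$. The set $L_j$ is now determined by $e$, $B$ and the restriction of $X_j$ to $B$.

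If $X_j(e)=1$, then $X_j^w=X_j$ and there is no difference. If $X_j(e)=0$, the two states are $M(X_j^{e\to0})$ and $M(X_j^{e\to1})$. Lemma~\ref{lem:index} with $m=Nr$ and data processing give the bound.
\end{proof}

\begin{lemma}\label{lem:main}
A one-pass algorithm that properly colors $3kr$-colorable graphs on $N=2^kr$ vertices with at most $N/(30k)$ colors uses space at least $Nr/(2500k^4)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:chi} and averaging, we can fix the random string so that the algorithm succeeds on the planted stream with probability at least $2/3$. Let $\varphi$ be its output. Let $\mathcal B$ be the event that
\begin{enumerate}
\item $\varphi$ uses at most $N/(30k)$ colors,
\item no edge of phase $k+1$ is monochromatic, and
\item $w$ is not an exposed vertex of $L_k$.
\end{enumerate}
This event is determined by the view.

Consider the planted stream. Suppose that $w$ is exposed because of a pair $w,v$ of level $j$. By~\eqref{eq:label} this pair is governed by the entry $X_j^w(w,s_j)=1$, so it is a monochromatic edge. Hence success implies $\mathcal B$, and $\Pr[\mathcal B]\ge2/3$.

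In the plain stream, $w$ is independent of the output, the shifts and the live sets. We have $\Pr[w\notin L_k]\le2k\theta=1/10$. When the first two conditions hold, Lemma~\ref{lem:exposed} shows that at most $(2k+1)N/(30k)\le N/10$ vertices of $L_k$ are unexposed. Hence $\Pr[\mathcal B]\le1/5$.

The two views therefore have distance more than $2/5$. By Lemma~\ref{lem:views}, $20k^2\sqrt{S/(Nr)}\ge2/5$.
\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:find}]
Let $k$ be the smallest positive integer with $2^k\ge90\alpha k^2$. Then $k=O(\log\alpha)$ and $2^k\le180\alpha k^2$. So $2^k\le n$ if $c_0$ is small enough. Put $r=\lfloor n/2^k\rfloor\ge n/2^{k+1}$. An $\alpha$-approximate coloring of a $3kr$-colorable graph has at most $3\alpha kr\le N/(30k)$ colors. By Lemma~\ref{lem:main}, the space is at least
\[
\frac{2^kr^2}{2500k^4}=\Omega\!\left(\frac{n^2}{2^kk^4}\right)=\Omega\!\left(\frac{n^2}{\alpha\log^6\alpha}\right).\qedhere
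\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $r=\lfloor q/(3\log n)\rfloor$ and $k=\lfloor\log(n/r)\rfloor$. Then $1\le k\le\log n$ and $n/2<N\le n$. Hence $3kr\le q$ and $N/(30k)\ge n/(60\log n)$. Lemma~\ref{lem:main} gives space $\Omega(nq/\log^5n)$.
\end{proof}

\section{Estimating the chromatic number}\label{sec:est}

The planted vertex of Section~\ref{sec:find} changes the chromatic number by at most one. To fool an estimator we have to change the graph inside all the classes. An algorithm can afford to store the whole neighborhoods of a few vertices, so the change must be invisible from them.

\medskip\noindent
{\bf Patterns.}
We now merge $g$ classes at a time, where $g$ is a large constant. Between the merged classes we place a random pattern on $g$ vertices. In one case the pattern has small chromatic number, and in the other it has only small independent sets. A merged class is then an iterated lexicographic product of patterns, so the gap multiplies over the levels. The two kinds of patterns look exactly alike from any $\tau$ vertices, for a large constant $\tau$. To tell them apart, an algorithm has to correlate many vertex-disjoint pairs of one pattern, before it knows where the pattern lies.

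\subsection{Construction details}

Let $c,\tau\ge1$ be integers. Lemma~\ref{lem:pattern} provides an integer $A\ge2$ and two distributions $\mu_0,\mu_1$ of graphs on $[g]$, where $g=A^{c+1}$, with the following properties.
\begin{enumerate}
\item[(P1)] Every graph in the support of $\mu_0$ is $A$-colorable.
\item[(P2)] Every graph $H$ in the support of $\mu_1$ has $\ind(H)\le A^2$.
\item[(P3)] For every $T\subseteq[g]$ with $|T|\le\tau$, the set of edges meeting $T$ has the same law under $\mu_0$ and $\mu_1$.
\end{enumerate}

Let $k\ge1$, let $r$ be a positive multiple of $2^k$, and put $r_j=r/2^j$ and $N=g^kr$. Take a complete $g$-ary tree of height $k$ and place $r$ vertices at each leaf. Every node of height $j$ will have $r_j$ disjoint \emph{blocks}, numbered $1,\dots,r_j$. Each of them is a set of $g^j$ vertices below the node. The blocks of a leaf are its single vertices.

For $b\in\{0,1\}$ we define a random graph $G_b$. Each node $\xi$ of height $j\ge1$ makes the following choices, independently of the other nodes. Let $W_i$ be the set of block numbers of its $i$th child. We regard $W_1,\dots,W_g$ as disjoint sets of size $r_{j-1}$, and call an element of $W_1\times\dots\times W_g$ a \emph{transversal}.
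\begin{enumerate}
\item Choose a uniformly random sequence $z^1,\dots,z^{r_j}$ of pairwise disjoint transversals. Block number $l$ of $\xi$ is the union of the $g$ blocks named by $z^l$.
\item Choose a $g$-partite graph $Y_\xi$ on $W_1,\dots,W_g$. On each $z^l$, identified with $[g]$, place an independent sample from $\mu_b$. Every other pair from different parts is an edge independently with probability $1/2$.
\end{enumerate}
The stream begins with a clique on the $r$ vertices of each leaf. Then there is one phase for each inner node $\xi$, in order of increasing height. For each edge of $Y_\xi$, this phase inserts the complete bipartite graph between the two corresponding blocks. A pair of vertices is considered only at its lowest common ancestor, so no edge is repeated.

\subsection{Theoretical analysis}

We begin with the patterns. They are conflict graphs of systems of linear constraints, as in~\cite{FGLSS}. The use of many satisfying assignments to color such a graph goes back to Feige and Kilian~\cite{FK}. Systems that are consistent locally but not globally appear in the same role in Tulsiani's integrality gaps~\cite{Tul}. The scopes of our constraints form a Nisan--Wigderson design~\cite{NW}.

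\begin{lemma}\label{lem:pattern}
For all $c,\tau\ge1$ there are $A\ge2$ and distributions $\mu_0,\mu_1$ satisfying (P1)--(P3).
\end{lemma}
\begin{proof}
Let $t=c\tau$ and $\ell=(c+1)t$. Choose a prime $p>\ell$ and put $A=p^t$. We use two Reed--Solomon codes of length $\ell$.
\begin{itemize}
\item The code $\mathcal F\subseteq\F_p^\ell$ has dimension $t$. It has $A$ words, and any $t$ coordinates of a uniform word are independent and uniform.
\item The code $\mathcal C\subseteq\F_A^\ell$ has dimension $c$. It has $A^c$ words, and two distinct words agree in fewer than $c$ coordinates.
\end{itemize}
The vertex set is $\mathcal C\times\mathcal F$, of size $g$. The \emph{variables} are the elements of $[\ell]\times\F_A$. For an assignment $x$ of values in $\F_p$ to all variables, and for $C\in\mathcal C$, let $x_C\in\F_p^\ell$ have $i$th coordinate $x(i,C(i))$.

Given offsets $a=(a_C)_{C\in\mathcal C}$ with $a_C\in\F_p^\ell$, define a graph $H_a$ as follows. For each $i\in[\ell]$, the vertex $(C,f)$ gives the value $a_C(i)+f(i)$ to the variable $(i,C(i))$. Two vertices are adjacent if they give different values to some variable.

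\emph{Two choices of offsets.} Let $a^0$ be all zero. In $H_{a^0}$, vertices with the same $f$ are not adjacent. So this graph is $A$-colorable.

Now choose $a$ uniformly. The vertices of an independent set all agree with some assignment $x$, and there are $p^{\ell A}=A^{(c+1)A}$ assignments. Fix $x$. For each $C$, at most one vertex $(C,f)$ agrees with $x$, and there is one exactly when $x_C-a_C\in\mathcal F$. This has probability $p^{t-\ell}=A^{-c}$, independently for different $C$. Hence
\[
\Pr[\ind(H_a)\ge A^2]\le A^{(c+1)A}\binom{A^c}{A^2}A^{-cA^2}\le\frac{A^{(c+1)A}}{(A^2)!}<1,
\]
because $(A^2)!>A^{A^2-A}$ and $A\ge c+2$. Fix offsets $a^1$ with $\ind(H_{a^1})\le A^2$.

\emph{The distributions.} Let $\mu_b$ be the law of $H_a$ for
\[
a_C=a^b_C+x_C+f_C,
\]
where the assignment $x$ and the words $f_C\in\mathcal F$ are independent and uniform. Adding $x$ shifts all values given to a variable by the same amount. So $(C,f)\mapsto(C,f+f_C)$ is an isomorphism from $H_a$ to $H_{a^b}$. This proves (P1) and (P2).

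\emph{Proof of (P3).} Let $\mathcal T\subseteq\mathcal C$ be the set of first coordinates of the vertices in $T$. Call an entry $a_C(i)$ \emph{shared} if $C(i)=C'(i)$ for some $C'\in\mathcal T\setminus\{C\}$. Each $a_C$ has at most $c\tau=t$ shared entries. The edges meeting $T$ are a fixed function of the following three groups of entries:
\begin{enumerate}
\item the shared entries with $C\in\mathcal T$,
\item the other entries with $C\in\mathcal T$,
\item the shared entries with $C\notin\mathcal T$.
\end{enumerate}
We show that all these entries are independent and uniform, for either value of $b$.

The first group is uniform given $x$, because of the words $f_C$ with $C\in\mathcal T$. The entries of the second group involve distinct variables, none of which occurs in the first group. Condition on all words $f_C$ and on the values of $x$ at all other variables. This fixes the first group and leaves the second uniform. Finally, condition on $x$ and on the words $f_C$ with $C\in\mathcal T$. This fixes the first two groups, and the remaining words make the third uniform.
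\end{proof}

The next two lemmas establish the gap in the chromatic number.

\begin{lemma}\label{lem:yes}
We always have $\chi(G_0)\le(k+1)\,g\,r\,A^k$.
\end{lemma}
\begin{proof}
A block of height $j$ induces an $A^j$-colorable graph. Indeed, by induction we may color a vertex by the pair consisting of its color within its child block and the color of that child block in the pattern, using (P1). Fix such a coloring for every block.

The \emph{home} of a vertex is the highest block containing it. Color the vertex by four items: the height of its home, the position of the home's node among its siblings (say $1$ for the root), the number of the home, and its color within the home. This uses at most $(k+1)grA^k$ colors.

Two vertices with the same color and the same home are not adjacent. Suppose they have the same color but different homes, of height $j$. The nodes of these homes are distinct and have different parents. So the lowest common ancestor has height at least $j+2$. Its phase only joins vertices that lie in blocks of height at least $j+1$, and neither vertex does.
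\end{proof}

\begin{lemma}\label{lem:no}
Let $h=\lceil4\log N\rceil+1$. With probability at least $1-1/N$ we have $\chi(G_1)\ge N/(2^kghA^{2k})$.
\end{lemma}
\begin{proof}
Condition on all transversals. Consider an inner node $\xi$, two of its children, and $h$ blocks of each. Of the $h^2$ pairs between these blocks, at most $h$ lie in a chosen transversal. So the probability that $Y_\xi$ contains none of the pairs is at most $2^{-h(h-1)}\le N^{-4h}$. There are at most $N^{2h+3}$ choices of node, children and blocks. Hence, with probability at least $1-1/N$, every such choice spans an edge. Assume that this happens.

By (P2) and induction, an independent set within a block of height $j$ has at most $A^{2j}$ vertices. Let $V^*$ be the union of the blocks of the root. It has $N/2^k$ vertices, and each of them lies in a block of every node above it. Let $\iota_j$ be the largest size of an independent subset of $V^*$ that lies below a single node of height $j$. The leaves carry cliques, so $\iota_0\le1$.

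Let $J\subseteq V^*$ be an independent set below a node of height $j\ge1$. By our assumption, at most one child has $h$ or more blocks meeting $J$. That child contributes at most $\iota_{j-1}$ vertices to $J$. Every other child contributes at most $hA^{2(j-1)}$. So $\iota_j\le\iota_{j-1}+ghA^{2(j-1)}$, which gives $\iota_k\le ghA^{2k}$. Finally, $\chi(G_1)\ge|V^*|/\iota_k$.
\end{proof}

We now show that a single pattern at a random place is well hidden. The Fourier expansion is the one used for hidden matching problems~\cite{GKKRW,VY}. It reduces the claim to a bound for XOR random access codes of the kind proved in~\cite{BRW}. The weak form that we need has a short direct proof.

\begin{lemma}\label{lem:hide}
Suppose (P3) holds with $\tau=2\nu$. Let $Y$ be a uniformly random $g$-partite graph with parts of size $m$, and let $z$ be an independent uniform transversal. Let $Y^b$ be obtained by replacing the graph on $z$ with an independent sample from $\mu_b$. If $M$ is a function with at most $2^S$ values, then for every $\lambda>0$,
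\[
\tv\bigl((M(Y^0),z),\,(M(Y^1),z)\bigr)\le2^{g^2}\Bigl(\lambda^\nu+2\nu\,2^Se^{-\lambda^2m^2/2}\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Encode edges and non-edges by signs. For a graph $H$ on $[g]$ and a set $F$ of pairs from $[g]$, let $\pi_F(H)$ be the product of the signs of the pairs in $F$. Put $\hat\mu_b(F)=\E_{H\sim\mu_b}\pi_F(H)$. Let $Y[z]$ be the graph that $Y$ induces on $z$. Given $z$, the density of $Y^b$ with respect to the uniform distribution is
\[
2^{\binom g2}\mu_b(Y[z])=\sum_F\hat\mu_b(F)\,\pi_F(Y[z]).
\]
If $F$ has no matching of size $\nu$, then it has a vertex cover of size less than $2\nu$, and $\hat\mu_0(F)=\hat\mu_1(F)$ by (P3). For all other $F$ we have $|\hat\mu_0(F)-\hat\mu_1(F)|\le2$. So the distance is at most the sum, over the sets $F$ that contain a matching of size $\nu$, of
\[
\Delta_F=\E_z\sum_\sigma\Bigl|\E_Y\bigl[\mathbf 1_{M(Y)=\sigma}\,\pi_F(Y[z])\bigr]\Bigr|.
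\]
There are at most $2^{g^2}$ such sets.

Fix $F$ and a matching $e_1,\dots,e_\nu$ in it. Let $Y_i\in\{\pm1\}^{m^2}$ be the part of $Y$ between the two parts joined by $e_i$. By the triangle inequality, it suffices to bound $\Delta_F$ with all other entries of $Y$ fixed arbitrarily. Then $\pi_F(Y[z])=\pm\prod_iY_i(z_{e_i})$, where $z_{e_i}$ is the pair that $z$ selects and the sign depends only on $z$. The positions $z_{e_1},\dots,z_{e_\nu}$ are independent and uniform, because the $e_i$ are disjoint.

Let $B_\sigma$ be the set of tuples $(Y_1,\dots,Y_\nu)$ on which $M=\sigma$, and let $\delta_\sigma$ be its probability. We sum only over nonempty $B_\sigma$. By the Cauchy--Schwarz inequality,
\[
\Delta_F^2\le\sum_\sigma\delta_\sigma\,\E_z\Bigl(\E_{Y\in B_\sigma}\prod_iY_i(z_{e_i})\Bigr)^2
=\sum_\sigma\delta_\sigma\,\E_{Y,Y'\in B_\sigma}\prod_i\frac{\langle Y_i,Y_i'\rangle}{m^2},
\]
where $Y$ and $Y'$ are independent and uniform in $B_\sigma$. The last product is always at most $1$. It is at most $\lambda^\nu$ unless $|\langle Y_i,Y'_i\rangle|>\lambda m^2$ for some $i$. For fixed $Y$ and unrestricted uniform $Y'$, this event has probability at most $2\nu e^{-\lambda^2m^2/2}$ by Hoeffding's inequality. Conditioning on $Y'\in B_\sigma$ increases the probability by a factor of at most $1/\delta_\sigma$. Summing over the at most $2^S$ values of $\sigma$ gives $\Delta_F^2\le\lambda^\nu+2\nu2^Se^{-\lambda^2m^2/2}$.
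\end{proof}

\begin{lemma}\label{lem:hybrid}
Let $\tau=2\nu$ and $\lambda>0$. The final states of a deterministic algorithm with space $S$ on $G_0$ and on $G_1$ have distance at most
\[
N\,2^{g^2}\Bigl(\lambda^\nu+2\nu\,2^Se^{-\lambda^2r_k^2/2}\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
There are $\sum_{j=1}^kg^{k-j}r_j\le N$ patterns in total. We change their distributions from $\mu_0$ to $\mu_1$ one at a time.

Consider the step that changes the pattern on the transversal $z^l$ of a node $\xi$ of height $j$. Fix the choices of all other nodes. They are expressed in block numbers, so they are independent of the choices of $\xi$. Fix also the other transversals of $\xi$, and all entries of $Y_\xi$ that involve one of their blocks.

In each $W_i$ there remain $m=r_{j-1}-(r_j-1)>r_k$ unused blocks. The transversal $z^l$ is uniform on them. Given $z^l$, the graph that $Y_\xi$ induces on them is distributed as $Y^0$ before the change and as $Y^1$ after it.

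The ancestors of $\xi$ come later in the stream. So the state after the phase of $\xi$ is a function $M$ of this induced graph alone. The rest of the stream is determined by $z^l$. By Lemma~\ref{lem:hide} and data processing, the step contributes at most $1/N$ times the stated bound.
\end{proof}

We can now combine the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Put $\eta=\varepsilon/20$, $c=\nu=\lceil4/\eta\rceil$ and $\tau=2\nu$. The resulting numbers $A$ and $g$ depend only on $\varepsilon$. Throughout, $n$ is sufficiently large in terms of $\varepsilon$.

Let $k$ be the smallest integer with $g^k\ge\alpha n^{2\eta}$. Then $g^k\le\alpha n^{3\eta}\le n$, and
\[
2^k\le A^{4k}=(g^k)^{4/(c+1)}\le n^\eta .
\]
Choose $r=2^k\lfloor n/(2g)^k\rfloor$. Since $\alpha\le n^{1-20\eta}$, we have
\[
r_k=\lfloor n/(2g)^k\rfloor\ge n^{1-5\eta}/\alpha\ge n^{15\eta},\qquad n/2\le N\le n .
\]

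Let $q=(k+1)grA^k$. By Lemma~\ref{lem:yes}, $\chi(G_0)\le q$. By Lemma~\ref{lem:no}, with probability $1-o(1)$,
\[
\frac{\chi(G_1)}{q}\ge\frac{g^k}{(k+1)g^2h\,2^kA^{3k}}\ge\frac{g^k}{(k+1)g^2h\,A^{4k}}\ge\frac{\alpha n^\eta}{(k+1)g^2h}>\alpha,
\]
because $k$ and $h$ are $O(\log n)$. So the output of an $\alpha$-estimation algorithm exceeds $\alpha q$ with probability at most $1/3$ on $G_0$, and with probability at least $2/3-o(1)$ on $G_1$.

Suppose that the algorithm has space $S<n^{2-\varepsilon}/\alpha^2\le n^{-10\eta}r_k^2$. Take $\lambda=n^{-\eta}$. Then $\lambda^\nu\le n^{-4}$ and
\[
2^Se^{-\lambda^2r_k^2/2}\le\exp\bigl(-n^{-2\eta}r_k^2/4\bigr)\le\exp(-n^\eta).
\]
By Lemma~\ref{lem:hybrid}, for every value of the random string the final states on $G_0$ and $G_1$ have distance $O(1/n)$. This contradicts the previous paragraph.
\end{proof}

\section{Conclusions}\label{sec:concl}

Measured by the approximation ratio, the two simplest one-pass algorithms for graph coloring are essentially optimal, even when no edge is ever deleted. The remaining losses are a factor $\log^6\alpha$ for finding a coloring and a factor $n^{o(1)}$ for estimation. It would be interesting to make the second one polylogarithmic.

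Our hard graphs have chromatic number roughly $n/\alpha$ or more. For finding a coloring in semi-streaming space this is only polylogarithmic, but for estimation it is about $\sqrt n$. The proofs do not cover graphs of constant chromatic number, where better algorithms exist for $3$-colorable graphs~\cite{Tho}. In particular, we do not know whether one semi-streaming pass can find an $n^{1-\Omega(1)}$-coloring of a $3$-colorable graph. Both constructions also depend on the order of the edges and on the absence of a second pass, so they leave the trade-offs for random-order and multi-pass streams open.

\end{document}
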